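# Nearly optimal counterexamples to the topological Tverberg conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r$ not be a prime power. Basu and Ghosh showed that, for certain subgroups of $\Sigma_r$, there is no equivariant obstruction to weak forms of the topological Tverberg conjecture. We construct equivariant maps for the full symmetric group, in a special form that produces actual counterexamples. We obtain almost $r$-embeddings $\Delta_{r(d-1)-1}\to\mathbb R^d$ for all $d\ge2$. When $r+1$ is a prime power, this determines the topological Tverberg number up to an error independent of $d$. We also show that the topological Tverberg conjecture fails for all $d\ge r$, which disproves a conjecture of Blagojević, Frick and Ziegler.

## 1. Introduction

All maps are continuous. A map $\Delta_N\to\mathbb R^d$ from the $N$-simplex is an *almost $r$-embedding* if the images of any $r$ pairwise disjoint faces have no common point. Let $N_r(d)$ be the least $N$ for which there is no such map. If $r$ is a prime power, then $N_r(d)=(r-1)(d+1)$ [BSS, Öz]. The topological Tverberg conjecture asserted this for all $r$.

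**From now on $r\ge6$ is not a prime power.** Write $[r]=\{1,\dots,r\}$, and let $W$ be the standard $(r-1)$-dimensional representation of $\Sigma_r$.

### Known results

*Equivariant maps.* An almost $r$-embedding $\Delta_{n-1}\to\mathbb R^d$ gives a $\Sigma_r$-map from the join $[r]^{*n}$ to $S(W^{d+1})$. Answering a question of Özaydin, Basu and Ghosh [BG] constructed $G$-maps $[r]^{*n}\to S(W^k)$ for all $n,k\ge1$. Their group $G$ is a cyclic group or a product of elementary abelian groups acting regularly, or the dihedral group when $r$ is odd.

Avvakumov, Karasev and Skopenkov [AKS] proved that every finite free $\Sigma_r$-complex maps equivariantly to $S(W^2)$. See [AK, AKu] for the target $S(W)$, and [Cr] for other groups. An equivariant map alone is not known to give an almost $r$-embedding without restrictions on the codimension.

*The smallest dimension.* Work of Özaydin, Mabillard–Wagner, Gromov, Frick and Blagojević–Frick–Ziegler gave counterexamples to the conjecture for $d\ge3r+1$ [Öz, MW, Gr, F, BFZ]. This was lowered to $3r$ in [MW] and to $2r+1$ in [AMSW]. An early version of [AMSW] states $2r$; see [BFZ, §4].

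*The size of $N_r(d)$.* Let $q$ be the least prime power greater than $r$. Then
$$r(d+1)-r\Big\lceil\frac{d+2}{r+1}\Big\rceil-1\ \le\ N_r(d)\ \le\ (q-1)d+r-1. \tag{1}$$
The lower bound is [AKS, Theorem 1.1]. It is the best known for large $d$, and its slope is $r-1+\frac1{r+1}$. The upper bound is [BFZ, Theorem 5.1].

Conjecture 5.5 of [BFZ] predicts that $N_r(d)=(r-1)(d+1)$ for $d\le r$, and that $N_r(d)=r(d+1)-1$ for $d>r$. The preprint [FS] concerns the upper bound in this conjecture; we do not use it.

### New results

Let $\chi_j:[r]^{*n}\to\{0,1\}^{*n}$ be the $n$-fold join of the indicator function of $j\in[r]$.

**Theorem A.** *For every $n\ge1$ there is a map $h:\{0,1\}^{*n}\to\mathbb R^2$ such that the $\Sigma_r$-equivariant map*
$$[r]^{*n}\longrightarrow(\mathbb R^2)^r,\qquad x\longmapsto\big(h(\chi_1x),\dots,h(\chi_rx)\big)$$
*misses the diagonal. In particular, there are $\Sigma_r$-maps $[r]^{*n}\to S(W^k)$ for all $n\ge1$ and $k\ge2$.*

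This extends the maps of Basu and Ghosh to every subgroup of $\Sigma_r$, in the range $k\ge2$ that occurs in the Tverberg problem. We do not treat $k=1$. The main gain is that the $j$-th coordinate depends only on $\chi_jx$. This has the following consequence.

**Theorem B.** *For every $d\ge2$ there is an almost $r$-embedding $\Delta_{r(d-1)-1}\to\mathbb R^d$. Thus $N_r(d)\ge r(d-1)$.*

This is strictly better than the lower bound in (1) for every $d\ge r$. It is within $2r-1$ of the value conjectured in [BFZ] for $d>r$. Combining it with the upper bound in (1) gives:

**Corollary.** *If $r+1$ is a prime power, then*
$$r(d-1)\le N_r(d)\le r(d+1)-1,\qquad\text{so}\qquad\lim_{d\to\infty}\frac{N_r(d)}d=r.$$

For example, $6d-6\le N_6(d)\le6d+5$, whereas the previous lower bound had slope $36/7$.

**Theorem C.** *For every $d\ge r$ there is an almost $r$-embedding $\Delta_{(r-1)(d+1)}\to\mathbb R^d$. In particular, there is an almost $6$-embedding $\Delta_{35}\to\mathbb R^6$.*

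The case $d=r$ disproves [BFZ, Conjecture 5.5]. Our results leave open the range $2\le d<r$ and the exact value of $N_r(d)$.

### Method

We use the prismatic maps of Mabillard and Wagner [MW], but no Whitney trick. Theorem C has a short elementary proof (§3), independent of Theorem A.

Theorem A rests on one observation: in characteristic $p\mid r$, a list of $r$ numbers with sum $1$ cannot be constant. This solves an algebraic form of the problem over $\mathbb F_p$. Étale cohomology turns that solution into an $\ell$-adic one for each prime $\ell\ne p$, in the spirit of the work of Quillen, Sullivan and Friedlander on the Adams conjecture. Since $r$ has two prime divisors, every $\ell$ is covered (§5). The resulting solutions are fixed by Frobenius, and this allows them to be glued (§4).

## 2. Sections and prismatic maps

Let $I$ be the poset of nonempty subsets of $[n]$, and let $\Delta^\tau$, for $\tau\in I$, be the faces of $\Delta_{n-1}$. A *section* of a diagram of spaces $Y:I\to\mathrm{Top}$ is a family of maps $s_\tau:\Delta^\tau\to Y(\tau)$ compatible with the inclusions $\tau\subset\tau'$. The nerve of $I_{\le\tau}$ is the barycentric subdivision of $\Delta^\tau$, so the space of sections is $\operatorname{holim}_IY$.

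Let $P_m$ denote Postnikov truncation. The homotopy fibres of $Y\to P_mY$ are $m$-connected. Lifting face by face gives:

$$\text{if } m\ge n-2,\text{ then }Y\text{ has a section if and only if }P_mY\text{ has one.} \tag{2}$$

For a finite set $A$, write points of $A^{*n}$ as $[t,a]$, with $t\in\Delta_{n-1}$ and $a\in A^n$. The coordinate $a_i$ is irrelevant when $t_i=0$. A *clique* in $[r]^\tau$ is a set of $r$ elements, any two of which differ in every coordinate.

**Lemma 1** (the prismatic construction, cf. [MW]). *Let $h:[r]^{*n}\to\mathbb R^c$ be a map. Suppose that for every $t$ and every clique $\{a^1,\dots,a^r\}\subset[r]^n$, the values $h[t,a^j]$ are not all equal. Then there is an almost $r$-embedding $\Delta_{rn-1}\to\mathbb R^{n-1+c}$.*

*Proof.* Label the vertices of $\Delta_{rn-1}$ by $[n]\times[r]$, so that $[r]^{*n}$ is a subcomplex. Extend $h$ to the whole simplex. Let $g:\Delta_{rn-1}\to\Delta_{n-1}\subset\mathbb R^{n-1}$ be the simplicial projection.

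Suppose that $x_1,\dots,x_r$ have pairwise disjoint supports and that $g(x_j)=t$ for all $j$. If $t_i>0$, each of the $r$ supports meets the $r$-element set $\{i\}\times[r]$. So each meets it in exactly one vertex, and these vertices are distinct. Hence $x_j=[t,a^j]$ for some clique, and the $h(x_j)$ are not all equal. Thus $(g,h)$ is an almost $r$-embedding. ∎

*Proof of Theorem B from Theorem A.* Take $n=d-1$ and $h$ as in Theorem A. Given a clique $\{a^1,\dots,a^r\}$, let $b_i$ be the unique $j$ with $a^j_i=1$. Then $\chi_1[t,a^j]=\chi_j[t,b]$ for all $j$. So $h\circ\chi_1$ satisfies the hypothesis of Lemma 1 with $c=2$. ∎

## 3. Proof of Theorem C

Put $n=r$ and $m=r-2\ge4$. Let $Z(\tau)$ be the space of functions $[r]^\tau\to\mathbb R$ that are nonconstant on every clique. The projections $[r]^{\tau'}\to[r]^\tau$ take cliques to cliques, so pullback makes $Z$ an $I$-diagram. A section $s$ of $Z$ gives a map $h[t,a]=s_{[n]}(t)(a)$ as in Lemma 1, with $c=1$.

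Let $S=\mathbb R^r\setminus\text{diagonal}\simeq S^m$. The ordered cliques in $[r]^\tau$ form the set $\Sigma_r^\tau$, on which $\Sigma_r$ acts freely by reordering. Put
$$Z'(\tau)=\operatorname{Map}_{\Sigma_r}(\Sigma_r^\tau,S).$$
This is a product of copies of $S$, one for each unordered clique. Evaluating a function on ordered cliques gives a map of diagrams $Z\to Z'$.

**Lemma 2.** *The spaces $Z(\tau)$ and $Z'(\tau)$ are $(m-1)$-connected, and $Z(\tau)\to Z'(\tau)$ is an isomorphism on $\pi_m$.*

*Proof.* For a clique $e$, let $D_e\subset\mathbb R^{[r]^\tau}$ be the subspace of functions constant on $e$. It has codimension $m+1$, and $Z(\tau)$ is the complement of the union of the $D_e$. The connectivity statement follows by general position.

Any $r-1$ elements of a clique determine the remaining one. So distinct cliques $e,e'$ share at most $r-2$ elements. If they meet, $D_e\cap D_{e'}$ has codimension $|e\cup e'|-1\ge r+1$. If they are disjoint, it has codimension $2r-2$. In both cases the codimension is at least $m+3$.

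Let $X$ be the complement of all these pairwise intersections. It is $(m+1)$-connected. The sets $D_e\cap X$ are disjoint closed submanifolds of $X$ with trivial normal bundles. Each is connected, because only subspaces of codimension at least $2$ have been removed from $D_e$. The Thom isomorphism gives
$$H_m(Z(\tau))\cong H_{m+1}(X,Z(\tau))\cong\bigoplus_e\mathbb Z,$$
with a basis of small spheres linking the $D_e$.

The sphere linking $D_e$ has degree $\pm1$ in the factor of $Z'(\tau)$ indexed by $e$, and degree $0$ in the other factors. So the map is an isomorphism on $H_m$, and the Hurewicz theorem finishes the proof. ∎

Thus $P_mZ\simeq P_mZ'$. By (2), $Z$ has a section if $Z'$ has one.

A section of $Z'$ is an equivariant map $\Sigma_r^{*r}\to S$. The source is a free complex of dimension $m+1$, so such a map exists by Özaydin's argument [Öz], which we recall. The only obstruction lies in $H^{m+1}_{\Sigma_r}(\Sigma_r^{*r};\pi_mS)$. Every Sylow subgroup of $\Sigma_r$ is intransitive on $[r]$, so it fixes a point of $S$. The obstruction therefore restricts to zero on every Sylow subgroup, and it vanishes by transfer.

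Lemma 1 now gives an almost $r$-embedding $\Delta_{r^2-1}\to\mathbb R^r$. This is the case $d=r$.

Finally, if $f:\Delta_N\to\mathbb R^d$ is an almost $r$-embedding, so is the map
$$\Delta_{N+r-1}=\Delta_N*\Delta_{r-2}\to\mathbb R^{d+1},\qquad \mu x+(1-\mu)y\mapsto(\mu f(x),\mu).$$
Indeed, a forbidden coincidence with $\mu>0$ would give one for $f$, and $\Delta_{r-2}$ has no $r$ disjoint nonempty faces. Induction on $d$ proves Theorem C. ∎

## 4. A local-to-global principle

### Binomial rings

A *binomial ring* is a torsion-free commutative ring closed under all the operations $x\mapsto\binom xj$. Examples are subrings of $\mathbb Q$, the rings $\mathbb Z_\ell$, and all $\mathbb Q$-algebras. Binomial rings are closed under limits, filtered colimits and tensor products.

Horel [Ho], building on work of Ekedahl and Toën, constructs a simplicial model category of cosimplicial binomial rings. Its weak equivalences are the quasi-isomorphisms, and its homotopy pushouts are derived tensor products. We work in the associated $\infty$-category.

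For a space $X$, let $\mathbb Z^X$ be its cosimplicial ring of integral cochains. For a binomial ring $\Lambda$, put
$$X\langle\Lambda\rangle=\operatorname{Map}(\mathbb Z^X,\Lambda).$$
We use the following facts from [Ho], for simply connected spaces of finite type.

* The natural map $X\to X\langle\mathbb Z\rangle$ is an equivalence.
* $\mathbb Z^{K(\mathbb Z,j)}$ is equivalent to the free object on $\mathbb Z[-j]$.
* The functor $X\mapsto\mathbb Z^X$ takes finite products to coproducts, and homotopy fibre sequences to homotopy pushouts.

It follows that $X\langle\Lambda\rangle$ is simply connected and that, naturally in $X$ and $\Lambda$,
$$\pi_j(X\langle\Lambda\rangle)=\pi_j(X)\otimes\Lambda. \tag{3}$$
For $X=K(\pi,j)$ with $\pi$ free, this is immediate from the last two facts. For finitely generated $\pi$, use a free presentation and the flatness of $\Lambda$. The general case follows from the Postnikov tower.

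For a $\mathbb Q$-algebra $R$, let $\underline X_R$ be the functor $R'\mapsto X\langle R'\rangle$ on $R$-algebras (in a fixed universe). Let $\mathcal O$ be the functor $R'\mapsto R'$. If $A^\bullet$ is a cofibrant model of $\mathbb Z^X$, then $X\langle R'\rangle$ is the simplicial set $\operatorname{Hom}(A^\bullet,R')$. So $\underline X_R$ is represented by the simplicial affine scheme $\operatorname{Spec}(A^\bullet\otimes R)$. By the Yoneda lemma, its cochains with coefficients in $\mathcal O$ are
$$C^*(\underline X_R;\mathcal O)\simeq\mathbb Z^X\otimes R. \tag{4}$$

### The principle

A *weighted flag* on a finite-dimensional rational vector space $H$ is a filtration $0=H_0\subset\dots\subset H_s=H$ together with positive integers $\kappa_1,\dots,\kappa_s$. An automorphism of $H\otimes R$ has *type* $\lambda\in R^\times$ if it preserves the filtration and acts on $(H_i/H_{i-1})\otimes R$ as the scalar $\lambda^{\kappa_i}$.

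**Proposition 3.** *Let $Y$ be an $I$-diagram of simply connected spaces, each homotopy equivalent to a finite complex. Fix a weighted flag on $H=\bigoplus_\tau\widetilde H^*(Y(\tau);\mathbb Q)$. Suppose that for every prime $\ell$ there are maps of $I^{\mathrm{op}}$-diagrams of cosimplicial binomial $\mathbb Z_\ell$-algebras*
$$\phi_\ell:\mathbb Z^Y\otimes\mathbb Z_\ell\xrightarrow{\ \simeq\ }\mathbb Z^Y\otimes\mathbb Z_\ell,\qquad\epsilon_\ell:\mathbb Z^Y\otimes\mathbb Z_\ell\to\mathbb Z_\ell,$$
*where the last diagram is constant, such that*

1. *$\epsilon_\ell\phi_\ell\simeq\epsilon_\ell$;*
2. *on $H\otimes\mathbb Q_\ell$, the map $\phi_\ell$ has type $\lambda_\ell$, where $\lambda_\ell$ is not a root of unity.*

*Then $Y$ has a section.*

*Proof.* Choose $m\ge n$ larger than every degree occurring in $H$. Put
$$P=P_mY,\qquad M(\Lambda)=\operatorname{holim}_IP\langle\Lambda\rangle.$$
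By (2), it suffices to show that $M(\mathbb Z)\neq\emptyset$. The functor $M$ has the following two properties.

**(M1)** It preserves filtered colimits.

**(M2)** If $\Lambda=\Lambda_1\times_{\Lambda_0}\Lambda_2$ and $\Lambda_1\oplus\Lambda_2\to\Lambda_0$ is onto, then $M(\Lambda)$ is the homotopy pullback of $M(\Lambda_1)\to M(\Lambda_0)\leftarrow M(\Lambda_2)$. In particular, $M$ preserves finite products.

Both hold for each $P(\tau)\langle-\rangle$ by (3). For (M2), note that $0\to\Lambda\to\Lambda_1\oplus\Lambda_2\to\Lambda_0\to0$ stays exact after tensoring with any abelian group, since $\Lambda_0$ is torsion-free. Both properties pass to the finite homotopy limit $M$.

For a $\mathbb Q$-algebra $R$, regard $\underline P_R$ as a functor on $I\times\{R\text{-algebras}\}$. Let
$$G(R)=\pi_0\operatorname{Aut}(\underline P_R),$$
where $\operatorname{Aut}$ is the space of self-equivalences. Naturally in $R$, this group acts on $\pi_0M(R)$. It also acts on $H\otimes R$, by (4) and the equality $H=\bigoplus_\tau\bigoplus_{0<i\le m}H^i(P(\tau);\mathbb Q)$.

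For a $\mathbb Q_\ell$-algebra $R$ we have $Y\langle R\rangle=\operatorname{Map}_{\mathbb Z_\ell}(\mathbb Z^Y\otimes\mathbb Z_\ell,R)$, and $P\langle R\rangle=P_m(Y\langle R\rangle)$ by (3). So $\phi_\ell$ defines an element of $G(\mathbb Q_\ell)$. Likewise $\epsilon_\ell$ defines a class in $\pi_0M(\mathbb Z_\ell)$. Its image $\sigma_\ell\in\pi_0M(\mathbb Q_\ell)$ is fixed by $\phi_\ell$.

**Step 1.** *The functor $G$ is an affine algebraic group over $\mathbb Q$. The kernel of its action on $\Pi=\bigoplus_{\tau,\,j\le m}\pi_j(Y(\tau))\otimes\mathbb Q$ is unipotent.*

This is a version for diagrams of a theorem of Sullivan [Su] and Wilkerson. We use two facts about group-valued functors on $\mathbb Q$-algebras.

(a) A homomorphism from a unipotent group to a vector group is linear in exponential coordinates. So its pointwise cokernel is a vector group.

(b) Suppose that $1\to N\to E\to Q\to1$ is exact on $R$-points for all $R$, and that $N$ and $Q$ are affine algebraic groups. Lifting the universal point of $Q$ gives $E\cong N\times Q$ as set-valued functors. So $E$ is an affine algebraic group. It is unipotent if $N$ and $Q$ are.

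Put $\mathcal E_j(R)=\operatorname{Aut}(\underline{P_jY}_R)$. We show by induction on $j$ that each $\pi_i\mathcal E_j$ is an affine algebraic group, and that it is unipotent for $i\ge1$. For $j=1$ these groups are trivial.

Let $j\ge2$ and $L=\pi_j(Y)\otimes\mathbb Q$. By (3), the $j$-th homotopy group of $\underline{P_jY}_R$ is $L\otimes\mathcal O$. Additive polynomial maps over a $\mathbb Q$-algebra are linear. Hence the automorphism group of $L\otimes\mathcal O$ is $\operatorname{Aut}(L)(R)$, where $\operatorname{Aut}(L)\subset\prod_\tau GL(L(\tau))$ is the closed subgroup of automorphisms of the diagram $L$.

A diagram of simply connected $j$-types is classified by its $(j-1)$-truncation, its $j$-th homotopy group and its $k$-invariant (see [Lu, §7.2.2]). This gives a fibre sequence, natural in $R$,
$$\mathcal E_j(R)\to\mathcal E_{j-1}(R)\times\operatorname{Aut}(L)(R)\to\operatorname{Map}\big(\underline{P_{j-1}Y}_R,\,K(L\otimes\mathcal O,j+1)\big).$$
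The second map is the orbit map of the $k$-invariant.

By (4), the last space is computed by a finite homotopy limit, over pairs $\tau\subset\tau'$, of the complexes $C^*(P_{j-1}Y(\tau);\mathbb Q)\otimes L(\tau')\otimes R$. Its homotopy groups therefore have the form $E_i\otimes R$, with $E_i$ finite-dimensional over $\mathbb Q$.

Let $Q_i$ be $\pi_i$ of the middle term. The long exact sequence gives pointwise exact sequences of groups
$$1\to\operatorname{coker}(Q_{i+1}\to E_{i+1})\to\pi_i\mathcal E_j\to Q_i'\to1.$$
Here $Q_i'=\ker(Q_i\to E_i)$ for $i\ge1$, and $Q_0'$ is the stabilizer of the $k$-invariant. Natural maps between representable functors are algebraic, so $Q'_i$ is a closed subgroup of $Q_i$. Facts (a) and (b) complete the induction.

The kernel of $\pi_0\mathcal E_j\to\pi_0\mathcal E_{j-1}\times\operatorname{Aut}(L)$ is a vector group for each $j$. This gives the statement about $\Pi$.

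**Step 2.** *Let $B\subset G\times\mathbb G_m$ be the closed subgroup of pairs $(g,\lambda)$ such that $g^*$ has type $\lambda$ on $H$. Then $B=U\rtimes T$ over $\mathbb Q$, where $U=\ker\lambda$ is unipotent and $\lambda:T\to\mathbb G_m$ is an isomorphism.*

Let $F\supset\mathbb Q$ be a field and let $(g,\lambda)\in B(F)$. We claim that
$$\text{every eigenvalue of }g\text{ on }\Pi\otimes F\text{ is a positive power of }\lambda. \tag{5}$$

Fix $\tau$. By (4), $g$ induces a homotopy automorphism of the cochain algebra of $P(\tau)$ over $F$, and hence an automorphism of its Sullivan minimal model $\bigwedge V$. The action on the indecomposables $V^j$ is dual to the action on $\pi_j\otimes F$. For $2\le j\le m$ there is an equivariant exact sequence
$$H^j(Y(\tau);F)\to V^j\to H^{j+1}\big(\textstyle\bigwedge V^{<j}\big).$$
The eigenvalues on the left are positive powers of $\lambda$. Those on the right are nonempty products of eigenvalues on $V^{<j}$. Induction on $j$ proves (5).

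By (5) and Step 1, $U$ is unipotent. The image of $\lambda$ is closed and contains $\lambda_\ell$, which has infinite order, so it is all of $\mathbb G_m$. Thus $B$ is connected and solvable, and we take for $T$ a maximal torus defined over $\mathbb Q$.

**Step 3.** *There is a class $\sigma_0\in\pi_0M(\mathbb Q)$ such that, for every $\ell$, we have $\sigma_\ell=u_\ell\sigma_0$ for some $u_\ell\in U(\mathbb Q_\ell)$.*

Call $(g,\lambda)\in B(F)$ *regular* if $\lambda$ is not a root of unity. We first show that a regular element has exactly one fixed point in $\pi_0M(F)$.

A representative of $g$ defines a $\mathbb Z$-action on the diagram $P\langle F\rangle$. Each $P(\tau)\langle F\rangle$ is simply connected, and by (5), $g-1$ is invertible on its homotopy groups. The cohomology of $\mathbb Z$ with these coefficients vanishes, so the homotopy fixed point space $P(\tau)\langle F\rangle^{h\mathbb Z}$ is contractible. Homotopy limits commute, so $M(F)^{h\mathbb Z}$ is contractible. Its image in $\pi_0M(F)$ is exactly the fixed set of $g$, which is therefore a single point.

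In particular, commuting regular elements have the same fixed point.

Let $t_0\in T(\mathbb Q)$ be the element with $\lambda=2$, and let $\sigma_0\in\pi_0M(\mathbb Q)$ be its fixed point. Let $b_s$ be the semisimple part of $b=(\phi_\ell,\lambda_\ell)\in B(\mathbb Q_\ell)$. In a connected solvable group $U\rtimes T$ over a field $F$ of characteristic zero, every semisimple $F$-point is $U(F)$-conjugate to a point of $T(F)$ [Bo, 10.6 and 19.2]. So
$$b_s=u_\ell\,t\,u_\ell^{-1}\qquad\text{with }u_\ell\in U(\mathbb Q_\ell),\ t\in T(\mathbb Q_\ell).$$

The elements $b,b_s,t$ are regular. Since $t$ commutes with $t_0$, its fixed point is the image of $\sigma_0$. So the fixed point of $b_s$ is $u_\ell\sigma_0$. Since $b$ commutes with $b_s$, this point equals $\sigma_\ell$.

**Step 4.** *The space $M(\mathbb Z)$ is nonempty.*

By (M1), $\sigma_0$ comes from $M(\mathbb Z[1/D])$ for some integer $D\ge2$. Identify $U$ with an affine space $\mathbb A^e$ by exponential coordinates, so that the identity is the origin. Let $R=\mathbb Q[z_1,\dots,z_e]$ be its coordinate ring, and let $u\in U(R)$ be the universal point. Consider the ring maps
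$$R\ \longrightarrow\ \Lambda_0=\mathbb Q\times\prod_{\ell\mid D}\mathbb Q_\ell\ \longleftarrow\ \Lambda_2=\mathbb Z[1/D]\times\prod_{\ell\mid D}\mathbb Z_\ell,$$
where the first is evaluation at $0$ and at the points $u_\ell$.

The class $u\sigma_0\in\pi_0M(R)$ maps to $(\sigma_0,(\sigma_\ell)_{\ell\mid D})$, which comes from $M(\Lambda_2)$. Since $\mathbb Z[1/D]$ is dense in $\prod_{\ell\mid D}\mathbb Q_\ell$, we have $\mathbb Q+\Lambda_2=\Lambda_0$. By (M2), $M(\Lambda)\ne\emptyset$, where
$$\Lambda=\{f\in R:\ f(0)\in\mathbb Z[1/D]\ \text{ and }\ f(u_\ell)\in\mathbb Z_\ell\text{ for all }\ell\mid D\}.$$
By (M1), $M(\Lambda')\neq\emptyset$ for a subring $\Lambda'\subset\Lambda$ generated, as a binomial ring, by finitely many polynomials $f_1,\dots,f_k$.

Choose an integer $D'\ge1$ such that all $D'f_i$ have integer coefficients. For every $v\in(D'\mathbb Z[1/D])^e$ we then have $f_i(v)\in\mathbb Z[1/D]$, because $f_i(0)\in\mathbb Z[1/D]$. Such points $v$ are dense in $\prod_{\ell\mid D}\mathbb Q_\ell^e$. Choose $v$ so close to $(u_\ell)_{\ell\mid D}$ that $f_i(v)\in\mathbb Z_\ell$ for all $i$ and all $\ell\mid D$.

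Then every $f_i(v)$ is an integer. Evaluation at $v$ is therefore a ring map $\Lambda'\to\mathbb Z$, and so $M(\mathbb Z)\neq\emptyset$. ∎

## 5. Proof of Theorem A

### A diagram of schemes

For $\tau\in I$, consider the affine space over $\mathbb Z$ with coordinates $y_S$ indexed by the subsets $\emptyset\ne S\subsetneq\tau$. Put $y_\emptyset=0$ and $y_\tau=1$. For $a:\tau\to[r]$, let $D_a$ be the closed subscheme
$$y_{a^{-1}(1)}=y_{a^{-1}(2)}=\dots=y_{a^{-1}(r)}.$$
If $a$ is constant, $D_a$ is empty. If $a$ takes $k\ge2$ values, $D_a$ is a linear subspace of codimension $\min(k,r-1)\ge2$.

Let $\mathcal Y(\tau)$ be the complement of all the $D_a$. For $\tau\subset\tau'$, the formula $y'_S=y_{S\cap\tau}$ defines a morphism $\mathcal Y(\tau)\to\mathcal Y(\tau')$, because the preimage of $D_a$ is $D_{a|\tau}$. So $\mathcal Y$ is an $I$-diagram of schemes.

Let $Y=\mathcal Y(\mathbb C)$, with the usual topology. Each $Y(\tau)$ is the complement of finitely many complex subspaces of codimension at least $2$. It is therefore simply connected and homotopy equivalent to a finite complex.

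Suppose that $s$ is a section of $Y$. For $S\subset[n]$ with indicator vector $\mathbf 1_S$, put
$$h[t,\mathbf 1_S]=s_{[n]}(t)_S\in\mathbb C=\mathbb R^2.$$
For $t\in\Delta^\tau$ this depends on $S$ only through $S\cap\tau$. So $h$ is a well-defined map on $\{0,1\}^{*n}$. For $x=[t,a]\in[r]^{*n}$, the values $h(\chi_jx)=s_{[n]}(t)_{a^{-1}(j)}$ are not all equal, since $s_{[n]}(t)\notin D_a$.

It thus suffices to verify the hypotheses of Proposition 3 for $Y$.

### The solution in characteristic $p$

Fix a prime $\ell$. Since $r$ is not a prime power, we can choose a prime $p\mid r$ with $p\ne\ell$. Define
$$\mathcal A(\tau)=\Big\{w\in\mathbb A^\tau_{\mathbb F_p}:\ \sum_{i\in\tau}w_i=1\Big\}.$$
Extension by zero makes $\mathcal A$ an $I$-diagram of affine spaces. The formula $y_S=\sum_{i\in S}w_i$ defines a morphism of diagrams
$$\mathcal A\longrightarrow\mathcal Y. \tag{6}$$
Indeed, at a point mapping into $D_a$ we would have
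$$1=\sum_{j=1}^r y_{a^{-1}(j)}=r\,y_{a^{-1}(1)}=0.$$

Let $O\subset\overline{\mathbb Q}\subset\mathbb C$ be a strict henselization of $\mathbb Z_{(p)}$, with residue field $\overline{\mathbb F}_p$. Lift Frobenius to an automorphism of $O$, and extend it to a field automorphism $\gamma$ of $\mathbb C$. From (6) we get morphisms of diagrams of schemes
$$\mathcal Y_{\mathbb C}\longrightarrow\mathcal Y_O\longleftarrow\mathcal A_{\overline{\mathbb F}_p}. \tag{7}$$
They commute with the action of $\gamma$ on the base rings.

Let $\lambda_\ell$ be the scalar by which $\gamma$ acts on $\mathbb Q_\ell(-1)$. It is $p$ or $p^{-1}$, depending on conventions, so it is not a root of unity.

**Lemma 4.** *Let $X\subset\mathbb A^N_{\mathbb Z}$ be the complement of finitely many proper linear subspaces, each defined by equations of the forms $y_i=y_j$ and $y_i=0$.*

1. *The map $H^*_{\text{ét}}(X_O;\mathbb Z/\ell^\nu)\to H^*_{\text{ét}}(X_{\mathbb C};\mathbb Z/\ell^\nu)$ is an isomorphism for every $\nu$.*
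2. *There is a weighted flag on $\widetilde H^*(X(\mathbb C);\mathbb Q)$, independent of $\ell$, $p$ and $\gamma$, for which $\gamma$ has type $\lambda_\ell$ on $\widetilde H^*(X(\mathbb C);\mathbb Q_\ell)=\widetilde H^*_{\text{ét}}(X_{\mathbb C};\mathbb Q_\ell)$.*

*Proof.* We use induction on the number $s$ of subspaces. The rings $O$ and $\mathbb C$ are strictly henselian, and $\ell$ is invertible in both. So affine spaces over them have the $\mathbb Z/\ell^\nu$-cohomology of a point [Mi, VI.4]. This settles $s=0$.

Let $s=1$, and let $\kappa\ge1$ be the codimension of the subspace. After a change of coordinates over $\mathbb Z$, it is a coordinate subspace. Apply the Gysin sequence for smooth pairs [Mi, VI.5], which is compatible with base change. Over either base, the reduced cohomology is $\mathbb Z/\ell^\nu(-\kappa)$, in degree $2\kappa-1$. This proves both statements.

Now let the subspaces be $D_1,\dots,D_s$, with $s\ge2$. Let $X'$ be the complement of the first $s-1$, and let $X''$ be the complement of $D_s$. Then $X=X'\cap X''$. The union $X'\cup X''$ is the complement of the $s-1$ subspaces $D_i\cap D_s$, which are of the same form. Statement 1 follows from the Mayer–Vietoris sequence and the five lemma.

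For statement 2, consider the exact sequence of reduced cohomology of complex points
$$\widetilde H^*(X')\oplus\widetilde H^*(X'')\to\widetilde H^*(X)\to\widetilde H^{*+1}(X'\cup X'').$$
It is defined over $\mathbb Q$, and it is $\gamma$-equivariant after tensoring with $\mathbb Q_\ell$. Filter the middle term by the images of the flags on the left, followed by the preimages of the flag on the right, keeping the same weights. ∎

Applying Lemma 4(2) to each $\mathcal Y(\tau)$ gives a weighted flag on $\bigoplus_\tau\widetilde H^*(Y(\tau);\mathbb Q)$ that is independent of $\ell$.

### Passing to cochains

We use Friedlander's étale topological type [Fr, §§4, 5, 8]. It assigns functorially to a noetherian scheme $X$ a pro-simplicial set $X_{\text{ét}}=\{X_\alpha\}$, whose cohomology with constant finite coefficients is the étale cohomology of $X$. For $X$ of finite type over $\mathbb C$, a natural zigzag between $X_{\text{ét}}$ and the singular complex of $X(\mathbb C)$ induces the comparison isomorphism with finite coefficients.

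Let $\widehat C(X)$ be the degreewise $\ell$-adic completion of $\operatorname{colim}_\alpha\mathbb Z^{X_\alpha}$. The completion $\widehat\Lambda$ of a binomial ring $\Lambda$ is binomial. Indeed, it is a torsion-free $\mathbb Z_\ell$-algebra with $\widehat\Lambda/\ell^\nu=\Lambda/\ell^\nu$, and divisibility by $j!$ can be checked in these quotients. So $\widehat C$ is a contravariant functor to cosimplicial binomial $\mathbb Z_\ell$-algebras.

The complex $\widehat C(X)/\ell^\nu$ computes $H^*_{\text{ét}}(X;\mathbb Z/\ell^\nu)$. These groups are finite for all the schemes in (7), so for them $\widehat C$ computes $\ell$-adic cohomology.

Applying $\widehat C$ to (7) gives maps of $I^{\mathrm{op}}$-diagrams
$$\mathbb Z^Y\otimes\mathbb Z_\ell\ \simeq\ \widehat C(\mathcal Y_{\mathbb C})\ \xleftarrow{\ \simeq\ }\ \widehat C(\mathcal Y_O)\ \longrightarrow\ \widehat C(\mathcal A_{\overline{\mathbb F}_p})\ \xleftarrow{\ \simeq\ }\ \mathbb Z_\ell.$$
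The first equivalence comes from the comparison zigzag and the finiteness of the $Y(\tau)$. The second is Lemma 4(1). The last is the unit map, which is an equivalence because each $\mathcal A(\tau)$ is an affine space and $\ell\ne p$.

Let $\epsilon_\ell$ be the resulting composite from left to right. Let $\phi_\ell$ be the automorphism induced by the action of $\gamma$ on $\mathcal Y_{\mathbb C}$. The three arrows commute with $\gamma$, which acts trivially on $\mathbb Z_\ell$. Hence $\epsilon_\ell\phi_\ell\simeq\epsilon_\ell$. By Lemma 4(2), $\phi_\ell$ has type $\lambda_\ell$.

This holds for every prime $\ell$. By Proposition 3, $Y$ has a section. This proves Theorem A, and with it Theorem B. ∎
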